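\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newtheorem*{principle}{The Bias Principle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SZK}{\textbf{SZK}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\unsat}{``\texttt{unsatisfiable}''}
\newcommand{\dunno}{``\texttt{don't know}''}
\title{Random 3-SAT Refutation, Statistical Zero Knowledge\\ and One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that refuting random 3CNFs with $n$ variables and $Cn^{1.4}$ clauses, the density of the nondeterministic witnesses of Feige, Kim and Ofek, reduces in deterministic polynomial time to Statistical Difference, the complete problem for statistical zero knowledge. The reduction is sound on every satisfiable formula. We deduce that these formulas can be refuted in polynomial time unless one-way functions exist. The known unconditional polynomial-time algorithms need $\Omega(n^{1.5})$ clauses. We know of no earlier derivation of one-way functions from the hardness of \emph{refuting} random 3CNFs, an assumption that provides no hard distribution of satisfiable formulas.

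The same reduction turns any efficient sampler of random-looking satisfiable formulas of this density, with their assignments, into public-key encryption. With $(\log n)^{0.4}$ times more clauses, the witnesses themselves can be found in polynomial time unless distributionally collision-resistant hash functions exist.
\end{abstract}

\section{Introduction}
A \emph{random 3CNF} with $n$ variables and $m$ clauses is formed by drawing the clauses independently and uniformly. Once $m/n$ exceeds a certain constant the formula is almost surely unsatisfiable, and one would like to establish this efficiently. A \emph{refutation algorithm} has to declare almost all random formulas unsatisfiable, and may never say so of a satisfiable formula. Feige \cite{Fei02} conjectured that at large constant density this is impossible in polynomial time, and derived many inapproximability results from the conjecture.

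Spectral methods refute in polynomial time when $m=\Omega(n^{1.5})$ \cite{FO07}. Feige, Kim and Ofek \cite{FKO06} discovered that polynomial-size \emph{witnesses} of unsatisfiability exist already for $m=Cn^{1.4}$, and these were later turned into threshold Frege proofs \cite{MT14}. The known ways to find the witnesses take time $2^{n^{0.2+o(1)}}$. The recent subexponential algorithms for worst-case 3-SAT (see \cite{US26}) take time $2^{n^{1-o(1)}}$, which is much larger. Tzameret \cite{Tza13} singled out polynomial-time refutation at $n^{1.4}$ clauses as the frontier problem of the area. He reduced it to feasible interpolation for resolution over quadratic equations, and to weak automatizability of resolution over linear equations.

Here we locate this problem relative to the basic assumptions of cryptography. Hardness of refutation is a weak form of average-case hardness. It says that an efficient algorithm which rejects most random formulas must also reject \emph{some} satisfiable formula, and it gives no means of generating such formulas. A one-way function, in contrast, generates hard instances together with their solutions. For general \textbf{NP} problems no relativizing argument leads from the first kind of hardness to the second \cite{HN22}. We show that for random 3-SAT at the Feige--Kim--Ofek density the implication does hold.

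\subsection{Results}
Identify a Boolean circuit with the distribution of its output on a uniform input, and write $\dist$ for statistical distance. \emph{Statistical Difference} is the promise problem of telling whether two circuits have distance at least $2/3$ or at most $1/3$. It is complete for \SZK, the class of promise problems with statistical zero-knowledge proofs \cite{SV03}. In the following statements $C$ is a sufficiently large absolute constant and $m$ is polynomially bounded.

\begin{theorem}\label{thm:szk}
There is a deterministic polynomial-time algorithm that maps a 3CNF $F$ to a pair of circuits $(D_0,D_1)$ such that:
\begin{enumerate}
\item if $F$ is satisfiable then $\dist(D_0,D_1)\ge 2/3$;
\item if $F$ is random with $m\ge Cn^{1.4}$ clauses then $\dist(D_0,D_1)\le 1/3$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
If Statistical Difference is solvable in deterministic polynomial time, then random 3CNFs with $m\ge Cn^{1.4}$ clauses have a deterministic polynomial-time refutation algorithm.
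\end{corollary}

Worst-case hardness in \SZK\ is not known to imply one-way functions. However, the first item of Theorem~\ref{thm:szk} holds for \emph{all} satisfiable formulas, so an inverter has to succeed only on the random ones, which we can sample. This gives our main consequence.

\begin{theorem}\label{thm:owf}
If infinitely-often one-way functions do not exist, then random 3CNFs with $m\ge Cn^{1.4}$ clauses have a probabilistic polynomial-time refutation algorithm, which errs on each satisfiable formula with probability at most $2^{-n}$. They then also have a refutation algorithm computed by polynomial-size circuits, which never errs on a satisfiable formula.
\end{theorem}

If hard satisfiable formulas can be generated, we get more. A \emph{quiet planting} is a probabilistic polynomial-time sampler that on input $1^n$ outputs a 3CNF with $m$ clauses and a satisfying assignment, such that every probabilistic polynomial-time test distinguishes the formula from a random one with advantage at most $1/100$ for all large $n$. The way the assignment is hidden is unrestricted.

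\begin{theorem}\label{thm:pke}
If a quiet planting exists for some $m\ge Cn^{1.4}$, then public-key encryption exists.
\end{theorem}

Finally, at a slightly higher density, the witnesses themselves can be found by sampling collisions of a hash function.

\begin{theorem}\label{thm:crh}
If infinitely-often distributionally collision-resistant hash functions do not exist, then random 3CNFs with $m\ge Cn^{1.4}(\log n)^{0.4}$ clauses have a zero-error probabilistic polynomial-time refutation algorithm. The algorithm outputs a witness of the Feige--Kim--Ofek type.
\end{theorem}

All the theorems come from one random process. Regard a clause on variables $a,b,z$ as an edge $\{a,b\}$ of colour $z$. Place $w=\Theta(n^{0.2})$ tokens on random vertices, and repeatedly move two tokens along two edges of the same colour. After $\Theta(w\log n)$ moves, publish the initial and final positions and ask for the product of the signs of the clauses that were used. A satisfying assignment satisfies all but an $O(n^{-0.2})$ fraction of the clauses as 3XORs, and so it predicts this product from the published positions. In a random formula the product is almost uniform, because the set of clauses used has more entropy than the positions.

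Two points need care. First, the walk may meet a logarithmic number of clauses that are violated as 3XORs, at places chosen by an adversary. We use the reversibility of the walk to show that the prediction keeps an inverse-polynomial advantage. Second, a reversible walk often undoes its own moves. We use a drift argument to show that it nevertheless gains entropy at a linear rate.

\subsection{Consequences and relations to previous work}
The results can be read in either direction.

\textbf{(i)} As statements about algorithms, they give new sufficient conditions for solving the problem posed in \cite{Tza13}. These conditions make no reference to proof systems. In particular, if cryptography is impossible then the spectral bound $n^{1.5}$ is not the threshold for efficient refutation.

\textbf{(ii)} As statements about hardness, they base cryptography on a refutation assumption. Distributional collision resistance, which comes out of Theorem~\ref{thm:crh}, is known to yield constant-round statistically hiding commitments \cite{BHKY19}.

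We do not obtain an unconditional refutation algorithm, and we do not decide the interpolation problems of \cite{Tza13}. Nor do we reach the constant density of Feige's conjecture. Since \SZK\ is contained in $\textbf{AM}\cap\textbf{coAM}$ \cite{For87,AH91}, proving Theorem~\ref{thm:szk} for $n^{1.4-\varepsilon}$ clauses would give nondeterministic refutation circuits at that density, and so would improve the exponent of \cite{FKO06}.

Several of our ingredients are borrowed. The passage from 3SAT to 3XOR is from \cite{Fei02,FKO06}. Our walk runs on an ordered version of the Kikuchi graph \cite{WEM19}, with clauses paired through a shared variable as in \cite{GKM22}. Extracting a bit from a random sum of noisy equations is the idea behind Regev's encryption scheme \cite{Reg09}. Brakerski, Lyubashevsky, Vaikuntanathan and Wichs \cite{BLVW19} used it to reduce a decoding problem to \SZK, at a noise rate for which the problem is solvable in quasipolynomial time. Bogdanov and Rosen \cite{BR23} gave interactive refutations for a different average-case problem, the nearest Boolean vector. The use of an inverter as a zero-knowledge prover goes back to Ostrovsky \cite{Ost91}, and a link from \SZK\ to distributional collision resistance appears in \cite{KY18}.

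For sparse equations the obvious analogue of \cite{BLVW19} sums $t$ independent random equations. At our density this compresses only when $t$ is about $n^{0.8}$, and by then the noise has destroyed the sum. Dao and Jain \cite{DJ24} met this obstacle and passed to a new assumption, Dense-Sparse LPN. The token walk avoids it: its sums compress already at length $n^{0.2}\log n$.

\paragraph{Comparison with Applebaum, Barak and Wigderson \cite{ABW10}.}
This is the closest earlier work. It builds public-key encryption from the hardness of 3XOR with $O(n^{1.4})$ equations and \emph{independent} noise of rate $n^{-0.2}$, using a planted even cover as the secret key. That assumption concerns one specific planted distribution. Theorem~\ref{thm:pke} accepts any samplable distribution of satisfiable formulas, and Theorems~\ref{thm:owf} and~\ref{thm:crh} need no planted distribution. The planting of covers in \cite{ABW10} suggests another route to one-way functions, which we do not pursue.

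\section{Preliminaries}
Logarithms are binary unless written $\ln$. Truth values are $\pm1$, with $+1$ for true. Asymptotic statements are for sufficiently large $n$. We use the following Chernoff bound for adaptive trials: if each of $r$ trials succeeds with conditional probability at least $p$ for as long as fewer than $rp/2$ have succeeded, then at least $rp/2$ succeed, except with probability $e^{-rp/8}$.

\subsection{Statistical difference and cryptographic primitives}
We quote three results. The first combines the closure of \SZK\ under complement with the polarization lemma.

\begin{fact}[\cite{Oka00,SV03}]\label{fact:reverse}
There is a deterministic polynomial-time map $(D_0,D_1,1^n)\mapsto(D_0',D_1')$ on pairs of circuits such that $\dist(D_0,D_1)\ge2/3$ implies $\dist(D_0',D_1')\le2^{-n}$, and $\dist(D_0,D_1)\le1/3$ implies $\dist(D_0',D_1')\ge1-2^{-n}$.
\end{fact}

A polynomial-time function is \emph{infinitely-often one-way} if, for every polynomial $p$, every probabilistic polynomial-time algorithm inverts it with probability below $1/p$ on infinitely many input lengths.

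\begin{fact}[\cite{IL89}]\label{fact:invert}
Suppose that infinitely-often one-way functions do not exist. For every polynomial-time function $f$ and polynomial $p$ there is a probabilistic polynomial-time algorithm $\mathsf{Inv}$ such that, for uniform $u$ of any sufficiently large length, $(u,f(u))$ and $(\mathsf{Inv}(f(u)),f(u))$ have distance at most $1/p(|u|)$.
\end{fact}

\begin{fact}[\cite{HR05}]\label{fact:amplify}
Let $\alpha,\gamma\in(0,1)$ be constants with $\alpha^2>\gamma$. Suppose that a public-key scheme for one uniformly random bit decrypts correctly with probability at least $(1+\alpha)/2$, and that every probabilistic polynomial-time adversary guesses the bit with probability below $(1+\gamma)/2$, for all large security parameters. Then semantically secure public-key encryption exists.
\end{fact}

A \emph{random collision} of a function $h$ is a pair $(\rho,\rho')$ where $\rho$ is a uniform input and $\rho'$ is uniform in $h^{-1}(h(\rho))$. An efficiently samplable family of length-decreasing polynomial-time functions is \emph{infinitely-often distributionally collision resistant} \cite{DI06,KY18} if there is a polynomial $p$ with the following property: for every probabilistic polynomial-time $\mathsf A$ and infinitely many $n$, the pair $(h,\mathsf A(h))$ has distance at least $1/p(n)$ from $h$ together with a random collision of $h$.

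\subsection{Refutation algorithms}
Each clause of a random 3CNF has a uniform set of three distinct variables and uniform signs. A refutation algorithm answers \unsat\ or \dunno, and on a random formula gives the first answer with probability $1-o(1)$. It must not give the first answer on any satisfiable formula. For a probabilistic algorithm we state the probability with which it may violate this requirement; \emph{zero-error} means that this probability is $0$.

\section{The bias principle}
\subsection{The core of a formula}
Let $N$ be the largest power of two with $3N\le n$, and fix disjoint sets $A,B,Z$ of $N$ variables each. Put $U=A\cup B$. A clause is \emph{tripartite} if it has one variable in each of $A,B,Z$. Throughout, $\Delta$ is a power of two with
\[
N^{0.4}\le\Delta\le N^{0.4}\log N,\qquad\text{and}\qquad M:=\Delta N .
\]
An \emph{instance} is a list $I$ of $M$ tripartite clauses. In a \emph{random instance} they are independent and uniform. The \emph{core} of a 3CNF is the list of its first $M$ tripartite clauses, if it has that many. A random clause is tripartite with probability above $1/36$. Hence a random 3CNF with $m\ge72M$ clauses has a core with probability $1-o(1)$, and conditioned on this the core is a random instance.

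Let the $k$th clause of $I$ have variables $a_k\in A$, $b_k\in B$, $z_k\in Z$. We call $e_k=\{a_k,b_k\}$ its \emph{edge} and $z_k$ its \emph{colour}. The list $H$ of the triples $(a_k,b_k,z_k)$ is the \emph{hypergraph} of $I$. Let $\sigma_k\in\{\pm1\}$ be the product of the three signs of clause $k$, and put $\sigma(S)=\prod_{k\in S}\sigma_k$ for $S\subseteq[M]$. For an assignment $x$ define
\[
E(x)=\{k:\ \sigma_kx_{a_k}x_{b_k}x_{z_k}=-1\}.
\]
These are the clauses that $x$ violates as 3XORs, that is, those with an even number of true literals. The next lemma is a version of the spectral step of \cite{Fei02,FKO06}.

\begin{lemma}\label{lem:test}
There is a deterministic polynomial-time test that a random instance passes with probability $1-o(1)$, and such that if $I$ passes, then each colour belongs to at most $2\Delta$ clauses, and every $x$ satisfying $I$ has $|E(x)|\le12N\sqrt\Delta$.
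\end{lemma}
\begin{proof}
The condition on colours is checked directly. It fails with probability at most $Ne^{-\Delta/3}$.

If $\ell_1,\ell_2,\ell_3$ are the values of the literals of a satisfied clause then $\prod_i(1-\ell_i)=0$, that is,
\[
1-\ell_1\ell_2\ell_3=\sum_i\ell_i-\sum_{i<j}\ell_i\ell_j .
\]
Sum this over all clauses. For a satisfying $x$, it expresses $2|E(x)|$ as a sum of three linear forms and three bilinear forms, each involving at most two of $A,B,Z$. For fixed $x$ and a random instance, each form is a sum of $M$ independent signs. By Hoeffding's inequality and a union bound, its maximum over $x$ exceeds $2N\sqrt\Delta$ with probability at most $2^{2N}e^{-2N}$.

By Grothendieck's inequality and semidefinite programming, one can compute in deterministic polynomial time a number between the maximum of each form and twice that maximum \cite{AN06}. The test requires all six numbers to be at most $4N\sqrt\Delta$.
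\end{proof}

\subsection{The token walk}
Fix the parameters
\[
K=2^{17},\qquad w=\frac{KN}{\Delta^2},\qquad \tau=4Kw\log(2N),\qquad T=\tau N^3 .
\]
Then $w$ is a power of two, $T$ is even, $w=N^{0.2-o(1)}$ and $\tau=O(N^{0.2}\log N)$.

\begin{definition}[Token walk]
A \emph{state} is a tuple $v\in U^w$, giving the positions of $w$ tokens. A tuple $(i,j,k,l)\in[w]^2\times[M]^2$ is \emph{enabled} at $v$ if
\[
i\ne j,\qquad k\ne l,\qquad z_k=z_l,\qquad v_i\in e_k,\qquad v_j\in e_l .
\]
The walk starts at a uniform state $v^0$ and takes $T$ steps. Each step draws a fresh uniform tuple. If the tuple is enabled, token $i$ crosses the edge $e_k$ and token $j$ crosses $e_l$; we call such a step a \emph{move} that \emph{uses} $k$ and $l$. Otherwise nothing happens.

Let $v^t$ be the state after $t$ steps, and $X_t$ the set of clauses used an odd number of times in these steps. Put $X=X_T$ and $Y=(v^0,v^T)$.
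\end{definition}

The walk depends only on $H$, and a polynomial-size circuit samples it exactly. The number of tuples is
\begin{equation}\label{eq:tuples}
w^2M^2=wKN^3 .
\end{equation}
For an assignment $x$, write $x(Y)=\prod_{i\le w}x_{v^0_i}x_{v^T_i}$.

\begin{lemma}\label{lem:basic}
For every instance the following hold.
\begin{enumerate}
\item Each $v^t$ is uniform on $U^w$.
\item Every colour occurs an even number of times in $X$. A vertex lies on an odd number of edges of $X$ iff it occurs an odd number of times in $Y$. Consequently $\sigma(X)\,x(Y)=(-1)^{|X\cap E(x)|}$ for every $x$.
\item If each colour belongs to at most $2\Delta$ clauses, then a given step uses a given clause with probability at most $4/(\Delta N^4)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A tuple that is enabled at $v$ is still enabled after the move, and applying it again leads back to $v$. So each tuple acts as an involution on states, which proves 1.

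A move uses two clauses of one colour, and the ends of their edges are the old and new positions of the two tokens. Adding these up modulo $2$ gives the first two claims of 2. The third follows by multiplying $\sigma_kx_{a_k}x_{b_k}x_{z_k}$ over $k\in X$.

For 3, the tuple contains the given clause and another clause of its colour with probability at most $2\cdot2\Delta/M^2$. By 1, two given distinct tokens lie on two given edges with probability $1/N^2$.
\end{proof}

Define the \emph{bias} of an instance by
\[
\beta(I)=\sum_y\bigl|\E[\sigma(X)\one_{Y=y}]\bigr|=\dist\bigl((Y,\sigma(X)),\,(Y,-\sigma(X))\bigr).
\]
All our theorems rest on the following statement. Part (a) is proved in Section~\ref{sec:sat} and part (b) in Section~\ref{sec:random}.

\begin{principle}\mbox{}
\begin{enumerate}
\item[(a)] If $I$ passes the test of Lemma~\ref{lem:test} and $x$ satisfies $I$, then
\[
\E[\sigma(X)\,x(Y)]\ \ge\ \exp\bigl(-768K^2N\log(2N)/\Delta^{2.5}\bigr).
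\]
\item[(b)] For a random instance, $\E_I\,\beta(I)\le3N^{-0.05}$.
\end{enumerate}
\end{principle}

\section{From the bias principle to refutation algorithms}\label{sec:reductions}
In this section $\Delta$ is the least power of two that is at least $C_0N^{0.4}$. The constant $C_0\ge1$ is chosen so that the right-hand side in part (a) is at least $N^{-0.01}$. With $C\ge144C_0$, the assumption $m\ge Cn^{1.4}$ gives $m\ge72M$.

\subsection{The reduction to Statistical Difference}
Put $r=\lceil N^{0.025}\rceil$. For an instance $I$ that passes the test and a bit $b$, let $D_b(I)$ output $r$ independent copies of $(Y,(-1)^b\sigma(X))$. If $I$ fails the test, let $D_b(I)$ output $b$.

\begin{lemma}\label{lem:gap}
If $x$ satisfies $I$, then a polynomial-time algorithm given $I$ and $x$ recovers $b$ from a sample of $D_b(I)$, with error $o(1)$ uniformly in $I$ and $x$. For a random instance, $\E_I\dist(D_0(I),D_1(I))=o(1)$.
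\end{lemma}
\begin{proof}
For the first claim we may assume that $I$ passes the test. Multiply the sign in each of the $r$ copies by the corresponding $x(Y)$. This gives $r$ independent signs whose common mean has sign $(-1)^b$ and absolute value at least $N^{-0.01}$. Their majority is wrong with probability at most $\exp(-rN^{-0.02}/2)=o(1)$.

For the second claim, the distance is at most $r\beta(I)$ when $I$ passes the test. By Lemma~\ref{lem:test} and part (b), its expectation is at most $o(1)+3rN^{-0.05}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:szk}]
If $F$ has a core $I$, output $(D_0(I),D_1(I))$. If it has none, or if $n$ is below a suitable constant, output two circuits at distance $1$. The core of a satisfiable formula is satisfiable, so the first claim of Lemma~\ref{lem:gap} gives item 1. The second claim and Markov's inequality give item 2.
\end{proof}

The corollary follows by answering \unsat\ exactly when the algorithm for Statistical Difference reports a small distance.

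\subsection{Refutation in the absence of one-way functions}
\begin{proof}[Proof of Theorem~\ref{thm:owf}]
Apply Fact~\ref{fact:reverse} to $(D_0(I),D_1(I))$ and call the result $(D'_0(I),D'_1(I))$. The two cases are now exchanged. The distance is at most $2^{-n}$ for every satisfiable $I$, and at least $1-2^{-n}$ for a $1-o(1)$ fraction of all instances. Consider the polynomial-time function
\[
f(I,b,\rho)=\bigl(I,\ D'_b(I)(\rho)\bigr),
\]
where $\rho$ is the input of the circuit, padded to a length that depends only on $n$. Instances can be encoded so that a uniform string is a random instance, because $N$ is a power of two. Take $\mathsf{Inv}$ from Fact~\ref{fact:invert} with error $o(1)$.

A \emph{trial} on $I$ draws uniform $b$ and $\rho$ and runs $\mathsf{Inv}$ on $f(I,b,\rho)$. It succeeds if the preimage returned contains the bit $b$. The refutation algorithm answers \dunno\ if $F$ has no core. Otherwise it runs $M^2$ independent trials on the core, and answers \unsat\ if at least three quarters succeed.

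Let $F$ be satisfiable. Then $D'_0(I)$ and $D'_1(I)$ are $2^{-n}$-close, so a trial succeeds with probability at most $0.6$, \emph{whatever} $\mathsf{Inv}$ does on this instance. The algorithm therefore errs with probability $2^{-\Omega(M^2)}\le 2^{-n}$.

Let $F$ be random. Write $p_0,p_1$ for the mass functions of $D'_0(I),D'_1(I)$. An exactly uniform preimage contains the wrong bit with probability
\[
\sum_y\frac{p_0(y)p_1(y)}{p_0(y)+p_1(y)}\ \le\ 1-\dist(D'_0(I),D'_1(I)).
\]
The average of this over $I$ is $o(1)$, and replacing the exact preimage by $\mathsf{Inv}$ adds $o(1)$. By Markov's inequality, for all but an $o(1)$ fraction of instances a trial succeeds with probability at least $0.9$. On these the algorithm answers \unsat\ with probability $1-o(1)$.

There are only $(8N^3)^M=2^{o(M^2)}$ instances. So all but an $o(1)$ fraction of the coin sequences make no error on any satisfiable instance. One such sequence also refutes a $1-o(1)$ fraction of the random formulas, and fixing it gives the circuits.
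\end{proof}

\subsection{Encryption from a quiet planting}
\begin{proof}[Proof of Theorem~\ref{thm:pke}]
To generate keys, sample $(F,x)$ from the planting. The public key is $F$ and the secret key is $x$. Call $F$ \emph{usable} if it has a core $I$ that passes the test. In that case encrypt a bit $b$ by a sample of $D_b(I)$, and decrypt as in Lemma~\ref{lem:gap}. If $F$ is not usable, the ciphertext is a constant.

Usability is decidable in polynomial time and holds for a random formula with probability $1-o(1)$. So it holds for the planted formula with probability at least $0.99-o(1)$, and decryption is correct with probability at least $0.98$.

If the public key is replaced by a random formula, Lemma~\ref{lem:gap} shows that no adversary guesses $b$ with probability above $1/2+o(1)$. Encrypting a random bit and checking the guess of an efficient adversary is an efficient test on $F$. Hence, with the planted key, such an adversary succeeds with probability at most $0.51+o(1)<0.52$. Apply Fact~\ref{fact:amplify} with $\alpha=0.96$ and $\gamma=0.04$.
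\end{proof}

\section{The bias of satisfiable formulas}\label{sec:sat}
We prove part (a) of the bias principle. Fix $I$ and $x$ as in the statement. Give a step the sign $-1$ if it uses exactly one clause of $E(x)$, and the sign $+1$ otherwise. By Lemma~\ref{lem:basic}(2), $\sigma(X)x(Y)$ is the product of the signs of all the steps. By Lemmas~\ref{lem:test} and~\ref{lem:basic}(3), the probability $q$ that a given step is negative satisfies
\[
q\le 12N\sqrt\Delta\cdot\frac{4}{\Delta N^4}=\frac{48}{N^3\sqrt\Delta}.
\]
The signs of different steps are dependent, and a union bound over the steps is too weak. Instead, let $W$ be the matrix indexed by states in which $W(v,v')$ is the sum of the signs of the tuples leading from $v$ to $v'$, divided by the number of all tuples. A tuple that leads from $v$ to $v'$ also leads from $v'$ to $v$, using the same clauses. Thus $W$ is symmetric.

Take inner products with respect to the uniform distribution on states, so that the all-ones vector $\one$ has norm $1$. Then $\langle\one,W\one\rangle=1-2q$, and $\E[\sigma(X)x(Y)]=\langle\one,W^T\one\rangle$, where $W^T$ is the $T$th power. Expand $\one$ in an orthonormal eigenbasis of $W$. Since $T$ is even, $\lambda\mapsto\lambda^T$ is convex on $\mathbb R$, and Jensen's inequality gives
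\[
\langle\one,W^T\one\rangle\ \ge\ (1-2q)^T\ \ge\ e^{-4qT}\ \ge\ \exp(-192\tau/\sqrt\Delta).
\]
Substituting $\tau=4K^2N\log(2N)/\Delta^2$ proves part (a). \qed

\section{The bias of random formulas}\label{sec:random}
We prove part (b). The plan is to discard a small set of exceptional runs of the walk, to show that the remaining runs give no set $X$ more than a tiny probability, and then to average over the signs.

A colour is \emph{live} at a state if some enabled tuple has clauses of that colour. A state $v$ is \emph{good} if:
\begin{itemize}
\item[(G1)] at least $128w$ colours are live at $v$;
\item[(G2)] for each colour $z$, at most $20$ pairs $(i,k)$ have $v_i\in e_k$ and $z_k=z$.
\end{itemize}
A set of clauses is \emph{thin} if each vertex of $U$ lies on at most two of its edges. A run is \emph{good at time $t$} if $v^t$ is good and $X_t$ is thin. It is \emph{good} if it is good at all times $0\le t\le T$.

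\paragraph{Step 1: most runs are good.}
Probabilities in this step are over both the random hypergraph and the walk. By Lemma~\ref{lem:basic}(1), each $v^t$ is uniform and independent of the hypergraph.

\begin{lemma}\label{lem:forest}
With probability at least $1-N^{-0.05}-N^{-0.1+o(1)}$, at all times $t\le T$ the tokens occupy distinct vertices and $X_t$ is thin.
\end{lemma}
\begin{proof}
Two distinct clauses have the same colour with probability $1/N$, so a step is a move with probability at most $N^{-3}$. The expected number of moves is therefore at most $\tau$. By Markov's inequality, except with probability $N^{-0.05}$ the tokens visit at most
\[
V:=w+2\tau N^{0.05}=N^{0.25+o(1)}
\]
vertices. Except with probability $w^2/N+2Ne^{-\Delta/3}$, the starting vertices are distinct and each vertex lies on at most $2\Delta$ edges.

Fix all the colours and all the coins of the walk, with distinct starting vertices, and reveal the edges gradually. To \emph{open} a vertex is to reveal which clauses have it as an endpoint. First open the starting vertices one at a time. Whenever a token crosses an edge whose other endpoint is not yet known, reveal that endpoint and then open it. The two crossings of a move are processed one after the other. This information suffices to run the walk. Given what has been revealed, the unknown endpoints are independent, and each is uniform among the unopened vertices on its side, $A$ or $B$.

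Call a clause \emph{half-open} if exactly one of its endpoints is known. Say that an opening \emph{clashes} if the opened vertex turns out to be the second endpoint of a half-open clause. The edge by which a token has just arrived is no longer half-open, so it causes no clash.

Stop the exploration before more than $V$ vertices are opened, or as soon as an opened vertex lies on more than $2\Delta$ edges. We have already bounded the probability that this happens. Until then there are at most $2\Delta V$ half-open clauses, so some opening clashes with probability at most
\[
V\cdot\frac{2\Delta V}{N-V}=N^{-0.1+o(1)}.
\]

Suppose that there is no stop and no clash. If both ends of an edge were opened before it was first crossed, the later of the two openings would have clashed. So the first crossing of each edge leads to a new vertex. The crossed edges thus form a forest with one starting vertex in each tree, and each token stays in its own tree. The edges that a walk in a tree crosses an odd number of times form a path. Hence every $X_t$ is a union of vertex-disjoint paths, and is thin.
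\end{proof}

\begin{lemma}\label{lem:state}
A fixed state $v$ with distinct entries is good for the random hypergraph, except with probability $O(N^{-3.4})$.
\end{lemma}
\begin{proof}
If (G2) fails then at least $11$ clauses of one colour have an endpoint in $v$. A given clause has a given colour and an endpoint in $v$ with probability at most $w/N^2$. So (G2) fails with probability at most
\[
N\,(Mw/N^2)^{11}=N\,(K/\Delta)^{11}=O(N^{-3.4}).
\]

For (G1), one of $A,B$ contains at least $w/2$ entries of $v$. Choose two disjoint sets $P,Q$ of $w/4$ such entries, and put $s=\Delta w/32$. For large $n$ we have $256w\le s\le N/2$.

Go through the first $M/2$ clauses, collecting the colours of those with an endpoint in $P$. While fewer than $s$ colours have been collected, each clause adds a new one with probability at least $w/(8N)$. Since $(M/2)\cdot w/(8N)=2s$, we collect $s$ colours except with probability $e^{-s/4}$.

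Now go through the last $M/2$ clauses, marking a collected colour when it appears on a clause with an endpoint in $Q$. While fewer than $128w$ colours are marked, each clause marks a new one with probability at least $\frac{w}{4N}\cdot\frac{s}{2N}$. Since
\[
\frac M2\cdot\frac{ws}{8N^2}=\frac{\Delta^2w^2}{512N}=\frac{Kw}{512}=256w,
\]
we mark $128w$ colours except with probability $e^{-32w}$. Every marked colour is live.
\end{proof}

There are $T+1=N^{3.2+o(1)}$ times. By Lemma~\ref{lem:state}, the probability that some $v^t$ has distinct entries but is not good is at most $N^{-0.2+o(1)}$. Together with Lemma~\ref{lem:forest} this gives
\begin{equation}\label{eq:good}
\Pr[\text{the run is not good}]\le2N^{-0.05}.
\end{equation}

\paragraph{Step 2: good runs drift away from every fixed set.}
\begin{lemma}\label{lem:drift}
For every hypergraph and every $S\subseteq[M]$,
\[
\Pr[\text{the run is good and }X=S]\le(2N)^{-4w}.
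\]
\end{lemma}
\begin{proof}
We may assume that $S$ is thin, as otherwise the probability is $0$. Put $\Phi_t=|X_t\triangle S|$. Condition on the first $t$ steps, and suppose that the run is good at time $t$. For a colour $z$, let $d_z$ count the pairs $(i,k)$ with $k\in X_t\triangle S$, $v^t_i\in e_k$ and $z_k=z$. Since $X_t$ and $S$ are thin, $\sum_zd_z\le4w$. By (G2), $d_z\le20$ for all $z$.

A move lowers $\Phi$ by $2$ if both its clauses are in $X_t\triangle S$, raises it by $2$ if neither is, and otherwise leaves it unchanged. At most $\sum_zd_z^2\le80w$ tuples are of the first kind. By (G1), at least $124w$ live colours have $d_z=0$. Each of these gives two tuples of the second kind, namely some $(i,j,k,l)$ and its mirror image $(j,i,l,k)$.

A tuple of the first kind doubles $2^{-\Phi/2}$, and one of the second kind halves it. Using \eqref{eq:tuples}, the conditional expectation of $2^{-\Phi_{t+1}/2}$ is at most
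\[
2^{-\Phi_t/2}\Bigl(1+\frac{80w-\frac12\cdot248w}{wKN^3}\Bigr)\ \le\ 2^{-\Phi_t/2}\,e^{-1/(KN^3)}.
\]
Let $\Psi_t$ equal $2^{-\Phi_t/2}$ if the run is good at all times before $t$, and $0$ otherwise. We have shown that $\E\Psi_{t+1}\le e^{-1/(KN^3)}\E\Psi_t$, and clearly $\Psi_0\le1$. On the event in the statement $\Psi_T=1$. Its probability is therefore at most
\[
e^{-T/(KN^3)}=e^{-4w\log(2N)}\le(2N)^{-4w}.\qedhere
\]
\end{proof}

\paragraph{Step 3: averaging over the signs.}
This is the computation of the leftover hash lemma. Fix the hypergraph $H$, and let $p(y,S)$ be the probability that the run is good, $Y=y$ and $X=S$. Then
\[
\beta(I)\le\Pr[\text{the run is not good}\mid H]+\sum_y\Bigl|\sum_Sp(y,S)\sigma(S)\Bigr|.
\]
Given $H$, the signs $\sigma_k$ are independent and uniform, and they do not affect $p$. So the random variables $\sigma(S)$ are orthonormal. There are $(2N)^{2w}$ values of $y$. By Cauchy--Schwarz and Lemma~\ref{lem:drift}, the expectation of the last sum is at most
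\[
\sum_y\Bigl(\sum_Sp(y,S)^2\Bigr)^{1/2}\le\Bigl((2N)^{2w}\sum_{y,S}p(y,S)^2\Bigr)^{1/2}\le(2N)^{-w}.
\]
Averaging over $H$ and using \eqref{eq:good}, we get $\E_I\beta(I)\le2N^{-0.05}+(2N)^{-w}\le3N^{-0.05}$. This proves part (b). \qed

\section{Reduction to sampling collisions}
It remains to prove Theorem~\ref{thm:crh}. An \emph{even cover} is a set of clauses in which every variable occurs an even number of times. A cover $S$ is \emph{inconsistent} if $\sigma(S)=-1$. Multiplying $\sigma_kx_{a_k}x_{b_k}x_{z_k}$ over $k\in S$ shows that an inconsistent even cover meets $E(x)$ for every $x$. Suppose that we have a list of $g\ge1$ inconsistent even covers, with each clause in at most $d$ members of the list. Then $|E(x)|\ge g/d$ for every $x$. This is the 3XOR principle of \cite{FKO06}, as it is called in \cite{Tza13}. By Lemma~\ref{lem:test}, for an instance that passes the test, such a list with
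\begin{equation}\label{eq:witness}
g/d>12N\sqrt\Delta
\end{equation}
is a witness of unsatisfiability, and it can be checked in deterministic polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:crh}]
Let $\Delta$ be the least power of two with
\begin{equation}\label{eq:delta}
\Delta^{2.5}>2304\,K^2N\log(2N),\qquad\text{equivalently}\qquad\sqrt\Delta>576\tau .
\end{equation}
Then $\Delta=\Theta((N\log N)^{0.4})$ is in the allowed range, and $m\ge72M$ if $C$ is large enough.

For a hypergraph $H$, let $h_H$ map the coins of the token walk to $Y$. With $H$ uniform, this is an efficiently samplable family of length-decreasing functions. Put $R=Mn$. By assumption there is a probabilistic polynomial-time $\mathsf A$ such that, for all large $n$, the pair $(H,\mathsf A(H))$ is within distance $1/(nR)$ of $H$ together with a random collision of $h_H$.

The refutation algorithm takes the core $I$ of the formula, applies the test, and runs $\mathsf A$ independently $R$ times on the hypergraph of $I$. For each pair $(\rho,\rho')$ returned, it forms
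\[
S=X(\rho)\triangle X(\rho').
\]
It keeps the sets that are inconsistent even covers. It answers \unsat\ if the test was passed and the sets kept satisfy \eqref{eq:witness}, and \dunno\ in every other case. Hence it never errs.

Now let the formula be random. Replacing the $R$ outputs of $\mathsf A$ by independent random collisions changes the probability of success by at most $1/n$. By Lemma~\ref{lem:test} and part (b) of the bias principle, we may fix an instance $I$ that passes the test and has $\beta(I)\le0.2$. For a random collision, the set $S$ has three properties.

First, it is an even cover, by Lemma~\ref{lem:basic}(2), since the two walks have the same $Y$.

Second, each of $\rho,\rho'$ is uniform. So by Lemma~\ref{lem:basic}(3) a given clause lies in $S$ with probability at most
\[
\mu:=2T\cdot\frac4{\Delta N^4}=\frac{8\tau}{M}.
\]

Third, conditioned on $Y=y$ the two walks are independent and identically distributed. With $\beta_y=\E[\sigma(X)\mid Y=y]$, we get
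\[
\Pr[\sigma(S)=-1]=\E\,\frac{1-\beta_Y^2}2\ \ge\ \frac{1-\beta(I)}2\ \ge\ 0.4 .
\]

We have $\mu R=8\tau n$. By the Chernoff bound and a union bound over the clauses, with probability $1-o(1)$ at least $R/3$ of the sets are inconsistent and no clause lies in more than $2\mu R$ of them. Then
\[
\frac gd\ \ge\ \frac1{6\mu}=\frac{\Delta N}{48\tau}\ >\ 12N\sqrt\Delta
\]
by \eqref{eq:delta}, and the algorithm has found a witness.
\end{proof}

\end{document}
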